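\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bF}{\bar{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Ind}{I}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Dist}{dist}

\title{On the common periodic points of birational surface maps}
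\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two birational selfmaps of a complex projective surface, with dynamical degrees greater than one, whose common periodic points are Zariski dense. We prove that they either share an iterate or are induced by automorphisms of the same abelian surface or algebraic torus. This settles a conjecture of Abboud on affine surfaces in characteristic zero. We also classify the non-elementary groups of birational surface maps with Zariski dense finite orbits.
\end{abstract}

\maketitle

\section{Introduction}
A recurring question in algebraic dynamics is to what extent a map is determined by its periodic points. Baker--DeMarco~\cite{BDM} and Yuan--Zhang~\cite{YZ} proved that two polarized endomorphisms with a Zariski dense set of common preperiodic points have the same preperiodic points. Here we study the question for birational selfmaps of a surface that are \emph{loxodromic}, that is, of dynamical degree $\lambda>1$. We call a point \emph{periodic} if its orbit is a cycle along which the map is a local isomorphism.

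Dujardin and Favre~\cite{DuF} showed that two loxodromic automorphisms of the affine plane over a number field share an iterate as soon as their common periodic points are Zariski dense. See~\cite{AZ,GZ} for recent progress on such maps. Cantat and Dujardin~\cite{CD} treated groups of automorphisms of projective surfaces over number fields. Assuming that the group contains both loxodromic and parabolic elements, they proved that the finite orbits are dense only when the group comes from an abelian surface. Abboud~\cite{Abb24} showed that two loxodromic automorphisms of a normal affine surface with dense common periodic points have the same periodic points. He obtained a common iterate for certain Markov surfaces, and conjectured that the algebraic torus and its quotients are the only affine surfaces on which a common iterate can fail to exist~\cite[Conjecture~1.1]{Abb24}.

All these results concern automorphisms, and the classifications rely on features of the particular surface or group. Our main theorem applies to all birational maps. Say that a subgroup $\Gamma\subset\Bir(X)$ is \emph{exceptional} if there exist
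\begin{itemize}
\item a surface $T$, which is either an abelian surface or $\Gm^2$;
\item a finite cyclic group $G$ of automorphisms of $T$, acting faithfully and by scalars on the invariant vector fields;
\item a birational map $X\dashrightarrow T/G$ under which every element of $\Gamma$ is induced by an automorphism of the variety $T$.
\end{itemize}

\begin{thm}\label{ThmA}
Let $f$ and $g$ be loxodromic birational selfmaps of a smooth complex projective surface. Assume that their common periodic points are Zariski dense. Then either $f^m=g^n$ for some nonzero integers $m$ and $n$, or the group $\langle f,g\rangle$ is exceptional.
\end{thm}

The second alternative does occur: torsion points are periodic for every group automorphism of $T$. The same proof gives a statement about finite orbits. By a \emph{finite orbit} of $\Gamma$ we mean a finite invariant set on which all elements of $\Gamma$ are defined and on which $\Gamma$ is transitive. Non-elementary groups are defined in~\S\ref{S:groups}.

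\begin{thm}\label{ThmB}
Let $X$ be a smooth complex projective surface and $\Gamma\subset\Bir(X)$ a non-elementary subgroup. If the union of the finite orbits of $\Gamma$ is Zariski dense, then $\Gamma$ is exceptional.
\end{thm}

Compared with~\cite{CD}, the group may have indeterminacy points, need not contain parabolic elements, and need not be defined over a number field. For affine surfaces we obtain Abboud's conjecture over $\C$, and hence in characteristic zero by the Lefschetz principle.

\begin{cor}\label{CorC}
Let $f$ and $g$ be loxodromic automorphisms of a normal complex affine surface $X_0$, with Zariski dense common periodic points. Then $f$ and $g$ share an iterate, unless $X_0$ is isomorphic to $\Gm^2$ or to the Cayley cubic $\Gm^2/\langle t\mapsto t^{-1}\rangle$.
\end{cor}

One step of the proof builds on an idea of Jonsson and Reschke~\cite{JR}. They split a global height into local terms, each bounded from one side, and use the nonnegativity of the height to control what happens along an orbit. In this way they verify the Bedford--Diller energy condition over number fields. Applied to Moriwaki's heights, their mechanism gives the energy condition for almost every complex embedding of a finitely generated field, and thus a supply of saddle points. Our main estimate also combines local bounds with nonnegativity, for the height of a linear space of algebraic relations rather than the height of a point. This shows that if $x$ is a suitable periodic point of \emph{one} element of the group, then
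\[
h(\gamma(x))=O\big((\deg\gamma)^{3/4}\big)
\]
for \emph{every} element $\gamma$ defined at $x$. The saving in the exponent forces the orbit of $x$ to be finite.

The rest of the argument takes place at a saddle point fixed by a free subgroup. On a $p$-adic disc around this point, all nontrivial elements of the subgroup have their fixed points in one common set. We deduce that the subgroup is formally linearizable. Over $\C$, the linearizing map converges and extends to a meromorphic map $\C^2\dashrightarrow X$, whose periods produce $T$.

Several other ingredients are borrowed. The recursive inequalities for degrees and heights follow Xie~\cite{Xie}, and the determinant estimates are instances of Bost's slope method~\cite{Bost}. The use of $p$-adic flows for groups of birational maps is due to Cantat and Xie~\cite{CX}. Looking for periods of a Poincar\'e function goes back to Ritt's work on commuting rational functions.

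\medskip
Background material is collected in~\S\ref{S:bg}. In~\S\ref{S:heights} we study heights of periodic points and reduce the main results to a single statement, Theorem~\ref{T:main}. The bound displayed above is proved in~\S\ref{S:free}, and the linearization in~\S\ref{S:padic}. The proofs are completed in~\S\ref{S:complex}.

\section{Background}\label{S:bg}
Let $X\subset\PP^M$ be a smooth complex projective surface. We assume that the embedding is nondegenerate and projectively normal, and we write $H$ for the hyperplane class and $\xi_0,\dots,\xi_M$ for the coordinates. The letter $C$ denotes constants that may change from line to line.

\subsection{Degrees}\label{S:deg}
For $\gamma\in\Bir(X)$, the pullback $\gamma^*H$ is always taken on a model of $X$ on which $\gamma$ is a morphism, so it is nef. Set $\deg\gamma:=(\gamma^*H\cdot H)$. The degree of a rational function is the degree of its polar divisor.

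\begin{lemma}\label{L:present}
A rational function $u$ that is regular at $x$ can be written $P/Q$, where $P$ and $Q$ are forms of degree $\deg u$ and $Q(x)\ne0$. A map $\gamma\in\Bir(X)$ that is defined at $x$ is given by forms of degree $\deg\gamma$ that do not all vanish at $x$.
\end{lemma}
\begin{proof}
An irreducible curve not containing $x$ lies on a hypersurface of the same degree not containing $x$, namely a cone over a general plane projection. So any effective divisor $D\not\ni x$ is dominated by the divisor of a form $Q$ of degree $(D\cdot H)$ with $Q(x)\ne0$. Apply this to the polar divisor of $u$, or to the preimage of a hyperplane missing $\gamma(x)$, and use projective normality.
\end{proof}
Thus composition with $\gamma$ multiplies the degree of a function, map or curve by at most $\deg\gamma$.

We shall also use Siu's inequality~\cite[Theorem~2.2.15]{Laz}: if $L$ is nef and $2t(L\cdot H)<(L^2)$, where $t>0$, then $L-tH$ is big.

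\subsection{Groups of birational maps}\label{S:groups}
By~\cite{Can11}, $\Bir(X)$ acts isometrically on a hyperbolic space with base point $o$, and $\cosh d(o,\gamma o)=\deg\gamma/(H^2)$. A loxodromic map $f$ has two fixed points on the boundary, and $\deg f^n\asymp\lambda(f)^{|n|}$.

A group is \emph{non-elementary} if it contains loxodromic elements $f$ and $f'$ without a common boundary fixed point. We may take $f'$ conjugate to $f$. For distinct $s,s'\in\{f^{\pm N},f'^{\pm N}\}$ we then have
\begin{equation}\label{e:transverse}
\deg s\asymp\lambda(f)^N\quad\text{and}\quad(s^*H\cdot s'^*H)=\deg(s's^{-1})\asymp\lambda(f)^{2N}
\end{equation}
as $N\to\infty$.

An elementary group containing a loxodromic element is either virtually cyclic or birationally conjugate to a group of automorphisms of $\Gm^2$ or of an abelian surface. For rational surfaces, see Cantat's appendix to~\cite{DP} and~\cite[\S7]{Ure}. Any other surface with a loxodromic map has a K3, Enriques or abelian minimal model~\cite{DF}, and in the first two cases the automorphism group acts discretely on cohomology, with finite kernel.

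\subsection{Height functions}\label{S:ht}
Let $F\subset\C$ be a finitely generated field over which $X$ is defined. Following Moriwaki~\cite[\S\S3--4]{Mor}, a big polarization of $F$ provides a measure space of absolute values $v$ satisfying the product formula $\int\log|a|_v\,dv=0$, compatibly with finite extensions. The Archimedean ones come from embeddings $F\hookrightarrow\C$, and their total mass is finite and positive. When $F$ is a number field, the integral is the usual sum over places.

The height of a point of $\PP^m(\bF)$ is $h([a_0:\dots:a_m]):=\int\log\max_i|a_i|_v\,dv$, and $h(a):=h([1:a])$. The Weil height machine and the Northcott property hold in this setting. In particular, the height associated to an effective divisor is bounded below outside its support.

For a subspace $W\subset\bF^m$ with Pl\"ucker vector $w$, set $h(W):=\int\log\|w\|_v\,dv$. Here $\|\cdot\|_v$ is the Hermitian norm if $v$ is Archimedean and the max norm otherwise. The product formula gives
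\begin{equation}\label{e:nonneg}
h(W)\ge0.
\end{equation}
If $W$ is cut out by independent linear forms $\varphi_1,\dots,\varphi_R$, then duality and Hadamard's inequality give $h(W)\le\sum_jh(\varphi_j)$, where $h(\varphi):=\int\log\|\varphi\|_v\,dv$.

A sequence in $X(\bF)$ is \emph{generic} if it eventually leaves every curve. Any Zariski dense subset of $X(\bF)$ contains such a sequence.

\subsection{Complex dynamics and the energy condition}\label{S:cd}
Let $f$ be loxodromic, of dynamical degree $\lambda$. By~\cite{DF,BD}, after a birational conjugacy either $f$ is an automorphism, or $X$ is rational, $f$ is not conjugate to an automorphism, and $f$ satisfies conditions (AS1) and (AS2) of~\cite[\S2.3]{JR}. In both cases we call $X$ a \emph{good model} for $f$. The energy condition reads
\begin{equation*}
\sum_{n\ge0}\lambda^{-n}\log\Dist(f^n(y),\Ind_f)>-\infty\quad\text{for all $y\in\Ind_{f^{-1}}$},\tag{BD}
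\end{equation*}
where $\Ind_f$ is the indeterminacy set.

\begin{theorem}[\cite{DF,BD,Duj}; see also~\cite{DDG}]\label{T:cd}
Assume that $X$ is a good model and that (BD) holds. There are positive closed $(1,1)$-currents $T^\pm$ that do not charge curves and satisfy $(f^{\pm1})^*T^\pm=\lambda T^\pm$. Their product $\mu=T^+\wedge T^-$ is an invariant probability measure that does not charge curves. Moreover, there are sets $P_n\subset\Supp\mu$ of saddle points fixed by $f^n$ such that $\lambda^{-n}\sum_{x\in P_n}\delta_x\to\mu$.
\end{theorem}

\section{Heights of periodic points}\label{S:heights}
In this section, $f$ is a loxodromic map of dynamical degree $\lambda$, defined over $F$.

\subsection{Bounded height}
An irreducible curve is \emph{periodic} if no iterate of $f$ contracts it and some nontrivial iterate maps it to itself. The following lemma is close to results in~\cite{Xie,MS}.

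\begin{lemma}\label{L:bounded}
There are finitely many periodic curves. The periodic points outside them are defined over $\bF$ and have bounded height.
\end{lemma}
\begin{proof}
By Siu's inequality, $(f^N)^*H+(f^{-N})^*H-3H$ is big for some $N$. So there is a curve $Z$ such that
\[
h(f^N(y))+h(f^{-N}(y))\ge3h(y)-C\quad\text{and}\quad\deg f^N(D)+\deg f^{-N}(D)\ge3\deg D
\]
for all points $y\in(X\smallsetminus Z)(\bF)$ and all irreducible curves $D\not\subset Z$. In a cycle of curves, a member of maximal degree must lie in $Z$. Hence there are finitely many periodic curves. The periodic points outside them are isolated, and thus defined over $\bF$.

Let $y$ be a point of maximal height in such a periodic orbit. If $y\notin Z$, then $h(y)\le C$. Otherwise $y$ lies on a component $D$ of $Z$ that is neither periodic nor ever contracted. For large $k$ we have $f^k(D)\not\subset Z$, so the second inequality shows that $\deg f^k(D)$ is unbounded. Fix $k$ with $\deg f^k(D)\ge3\deg D$. Then $h\circ f^k\ge2h-C$ on the normalization of $D$, and again $h(y)\le C$.
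\end{proof}

\subsection{The energy condition over finitely generated fields}
The next result is~\cite[Theorem~5.1]{JR} with the sum over places replaced by an integral.

\begin{proposition}\label{P:energy}
Let $X$ be a good model for $f$, and take $F$ large enough. Then (BD) holds for almost every Archimedean $v$.
\end{proposition}
\begin{proof}
We may assume that $f$ is not an automorphism. Let $\theta^+$ be the nef class with $f^*\theta^+=\lambda\theta^+$. Pick $y\in\Ind_{f^{-1}}$ and set $y_n:=f^n(y)$. There is nothing to prove if the Zariski closure of this orbit misses $\Ind_f$. Otherwise, $h_{\theta^+}$ is bounded below along the orbit, by~\cite[Proposition~2.5 and Lemma~4.9]{JR}.

Write $f=\pi_2\circ\pi_1^{-1}$, where $\pi_1$ is an isomorphism over $X\smallsetminus\Ind_f$. The class $\lambda\pi_1^*\theta^+-\pi_2^*\theta^+$ is represented by an effective $\pi_1$-exceptional $\R$-divisor $E$. Now $-E$ is $\pi_1$-nef, and $E$ is nonzero over each point of $\Ind_f$ by (AS2). So the support of $E$ is all of $\pi_1^{-1}(\Ind_f)$. Choose local heights $h_{E,v}\ge0$. Then
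\[
\int h_{E,v}(y_n)\,dv\le\lambda h_{\theta^+}(y_n)-h_{\theta^+}(y_{n+1})+C.
\]
After division by $\lambda^{n+1}$, the right-hand side telescopes. Hence $\sum_n\lambda^{-n}h_{E,v}(y_n)$ is integrable in $v$, and so is finite almost everywhere. For each Archimedean $v$ we have $-\log\Dist_v(\cdot,\Ind_f)\le C_v(1+h_{E,v})$, which gives~(BD).
\end{proof}

\begin{lemma}\label{L:saddle}
In the situation of Theorem~\ref{T:cd}, let $Z\subsetneq X$ be Zariski closed. Then $\Supp\mu$ contains a saddle point whose orbit avoids $Z$.
\end{lemma}
\begin{proof}
It suffices to show that, for an irreducible curve $D$, only $o(\lambda^n)$ points of $P_n$ have an orbit meeting $D$. If $D$ is periodic, this holds because $\mu$ does not charge curves. If $D$ is eventually contracted, it contains no periodic point. Otherwise, set $i:=\lfloor n/2\rfloor$. The maps $f^i$ and $f^{i-n}$ from the normalization of $D$ to $\PP^M$ are distinct and have degree $O(\lambda^{n/2})$. So they agree at $O(\lambda^{n/2})$ points, and the number in question is $O(n\lambda^{n/2})$.
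\end{proof}

\subsection{Spaces of relations}\label{S:rel}
Let $\gamma,\gamma'\in\Bir(X)$ be defined over $F$, and set $L:=\gamma^*H+\gamma'^*H$. Let $V_k\subset H^0(kL)$ be the span of the monomials of bidegree $(k,k)$ in the coordinates of $\gamma$ and $\gamma'$. Since $(\gamma,\gamma')$ is birational onto its image, both $V_k$ and $H^0(kL)$ have dimension $\frac12(L^2)k^2+o(k^2)$. We compute heights using a basis of $V_k$ made of monomials. At a general point $y$, evaluation defines a linear form $\mathrm{ev}_y$ on $V_k$, up to scaling, and
\begin{equation}\label{e:ev}
h(\mathrm{ev}_y)\le k\big(h(\gamma(y))+h(\gamma'(y))\big)+O(\log k).
\end{equation}

Given $u\in\bF(X)$ of degree $\delta\ge1$ and an integer $\tau\ge1$, set
\[
W_k:=\{(s,t)\in V_k^2\mid t=u^{\tau k}s\}.
\]
Let $R_k$ be the codimension of $W_k$ in $V_k^2$.

\begin{lemma}\label{L:W}
We have $R_k\le\frac12((L+\tau\delta H)^2)k^2+o(k^2)$. If the points $y\in X(\bF)$ with $h(\gamma(y))\le B$, $h(\gamma'(y))\le B$ and $h(u(y))\le b$ are Zariski dense, then
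\[
h(W_k)\le R_k\big((2B+\tau b)k+O(\log k)\big).
\]
\end{lemma}
\begin{proof}
Write $u=P/Q$ with forms of degree $\delta$. Then $W_k$ is the kernel of the map $(s,t)\mapsto sP^{\tau k}-tQ^{\tau k}$, with values in $H^0(k(L+\tau\delta H))$. This gives the first claim. By density, $W_k$ is cut out by $R_k$ of the forms $\mathrm{ev}_y(t)-u(y)^{\tau k}\mathrm{ev}_y(s)$, with $y$ as in the statement. The second claim thus follows from~\eqref{e:ev}.
\end{proof}

\subsection{An invariant height functional}
The following is a form of arithmetic equidistribution; compare~\cite{GV}. We include a proof valid over $F$.

\begin{proposition}\label{P:limit}
For every $u\in\bF(X)$ there is a number $\ell_f(u)$ such that $h(u(x_j))\to\ell_f(u)$ for every generic sequence $(x_j)$ of periodic points of $f$.
\end{proposition}
\begin{proof}
We may assume that $u$ is nonconstant. Consider two such sequences $(x_j)$ and $(x'_j)$. After dropping finitely many terms, Lemma~\ref{L:bounded} bounds the height on all their orbits by a constant $B$. In particular, $h(u(x_j))$ and $h(u(x'_j))$ are bounded. Pick $b>\liminf h(u(x_j))$ and $b'<\limsup h(u(x'_j))$. It suffices to prove that $b'\le b$.

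Use~\S\ref{S:rel} with $\gamma=f^n$ and $\gamma'=f^{-n}$. Let $(s_i,t_i)$, $1\le i\le r_k$, be a basis of $W_k$, with Pl\"ucker vector $w$. Among the $x'_j$ we can find points $y_1,\dots,y_{r_k}$ with $h(u(y_j))\ge b'$ and $\Delta:=\det(\mathrm{ev}_{y_j}(s_i))\ne0$. Replacing $s_i$ by $t_i$ in the $j$th column multiplies $\Delta$ by $u(y_j)^{\tau k}$. Hence, at every place,
\[
|\Delta|_v\prod_j\max\{1,|u(y_j)|_v\}^{\tau k}\le\|w\|_v\prod_j\|\mathrm{ev}_{y_j}\|_v.
\]
Take logarithms and integrate. By~\eqref{e:ev} and Lemma~\ref{L:W},
\[
r_k\tau b'\le R_k(2B+\tau b+o(1))+r_k(2B+o(1))\quad\text{as $k\to\infty$}.
\]
Now $(L^2)\asymp\lambda^{2n}$ and $(L\cdot H)\asymp\lambda^n$, while $r_k=2\dim V_k-R_k$. So, given $\tau$ and $\e>0$, we can choose $n$ such that $0<R_k\le(1+\e)r_k$ for large $k$. This yields $b'\le(1+\e)(b+2B/\tau)+2B/\tau$. Let $\e\to0$ and $\tau\to\infty$.
\end{proof}

We shall work with the following condition on a subgroup $\Gamma\subset\Bir(X)$.
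\begin{itemize}
\item[(IH)] For every finitely generated subgroup $\Gamma'\subset\Gamma$ and every sufficiently large $F$, there is a generic sequence $(x_j)$ in $X(\bF)$ such that $\ell(u):=\lim h(u(x_j))$ exists and is finite for all $u\in\bF(X)$, and $\ell(u\circ\gamma)=\ell(u)$ for all $\gamma\in\Gamma'$.
\end{itemize}
This condition is invariant under birational conjugacy and under automorphisms of $\C$. With $B:=1+\sum_i\ell(\xi_i/\xi_0)$, it implies
\begin{equation}\label{e:B}
\limsup_{j\to\infty}h(\gamma(x_j))<B\quad\text{for all $\gamma\in\Gamma'$}.
\end{equation}

\begin{lemma}\label{L:IH}
The groups in Theorems~\ref{ThmA} and~\ref{ThmB} satisfy (IH).
\end{lemma}
\begin{proof}
If $(x_j)$ and $(\gamma(x_j))$ are both generic sequences of periodic points of $f$, then $\ell_f(u\circ\gamma)=\ell_f(u)$ for all $u$. In Theorem~\ref{ThmB}, apply this to a loxodromic $f\in\Gamma$ and to points with finite orbit. In Theorem~\ref{ThmA}, it shows that $\ell_f$ is $f$-invariant and $\ell_g$ is $g$-invariant. A generic sequence of common periodic points gives $\ell_f=\ell_g$.
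\end{proof}

\begin{theorem}\label{T:main}
A non-elementary group satisfying (IH) is exceptional.
\end{theorem}
The proof occupies the rest of the paper.

\section{Dynamics of a free subgroup}\label{S:free}
Let $\Gamma$ be as in Theorem~\ref{T:main}, and pick $f,f'\in\Gamma$ as in~\S\ref{S:groups}. We take $X$ to be a good model for $f$, and $F$ large enough for (IH) to apply to $\langle f,f'\rangle$. Every embedding $F\hookrightarrow\C$ extends to an automorphism of $\C$, and being exceptional is invariant under such automorphisms. By Proposition~\ref{P:energy} we may therefore assume that $f$ satisfies~(BD).

\subsection{Two graphs}
Set $S:=\{f^{\pm N},f'^{\pm N}\}$ with $N$ large. By~\eqref{e:transverse} and Siu's inequality, there is an integer $q\ge2$ such that
\begin{equation}\label{e:q}
\deg s\le q^{11/10}\quad\text{and}\quad s^*H+s'^*H-(q+1)H\ \text{is big}
\end{equation}
for all distinct $s,s'\in S$. Represent these big classes by effective $\Q$-divisors. Choose a curve $Z$, defined over $F$, that contains their images in $X$ and is such that every $s\in S$ is an open immersion on $U:=X\smallsetminus Z$. For $y\in U(\bF)$ and for irreducible curves $D$ meeting $U$, we get
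\begin{align}
h(s(y))+h(s'(y))&\ge(q+1)h(y)-C,\label{e:convh}\\
\deg s(D)+\deg s'(D)&\ge(q+1)\deg D.\label{e:convd}
\end{align}

Let $\cG$ be the graph with vertex set $U(\bF)$ in which $y$ is joined to $s(y)$, by an edge labeled $s\in S$, whenever $s(y)\in U$. Define $\cG'$ in the same way, taking as vertices the irreducible curves that meet $U$. A path is \emph{reduced} if its word is, and a \emph{cycle} is a closed path whose word is nonempty and cyclically reduced.

Applying~\eqref{e:convd} at a vertex of maximal degree shows that \emph{$\cG'$ has no cycles}. Any given word can be followed from a general curve, so $f^N$ and $f'^N$ freely generate a free group.

\subsection{Growth of heights near a cycle}
Here is the main estimate.

\begin{proposition}\label{P:key}
Let $x$ lie on a cycle of $\cG$. There is a constant $C_x$ such that
\[
h(u(x))\le C_x(1+\ell(u))(\deg u)^{3/4}
\]
for every nonconstant $u\in\bF(X)$ that is regular at $x$.
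\end{proposition}
\begin{proof}
Repeating the cycle gives a reduced path $(\gamma_j(x))_{j\in\Z}$, where $\gamma_j$ is a word of length $|j|$. Set $L_n:=\gamma_n^*H+\gamma_{-n}^*H$. We work on models that are isomorphic to $X$ near $x$, and we write $D\succeq D'$ if $D-D'$ is $\Q$-linearly equivalent to an effective divisor not containing $x$. By the choice of $U$ we have $L_1\succeq(q+1)H\succeq L_0$, and $L_{j+1}+L_{j-1}\succeq(q+1)L_j$ for $j\ge1$. By induction, $L_{j+1}\succeq qL_j$ for $j\ge1$, so that
\begin{equation}\label{e:Ln}
L_n\succeq q^nH.
\end{equation}
Let $\delta:=\deg u$, and let $n$ be minimal with $q^n\ge2\delta$. The Hodge index theorem and~\eqref{e:q} give $(L_n^2)\le(L_n\cdot H)^2\le C\delta^{11/5}$. Form $V_k$ and $W_k$ as in~\S\ref{S:rel}, with $L=L_n$ and $\tau=1$. Since $R_k\le2\dim V_k$, Lemma~\ref{L:W} and~\eqref{e:B} show that, for large $k$,
\begin{equation}\label{e:hW}
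h(W_k)\le C(1+\ell(u))\delta^{11/5}k^3.
\end{equation}

\emph{Jets at $x$.} Set $m:=\lfloor k\delta^{11/15}\rfloor$. Let $W'\subset W_k$ consist of the pairs $(s,t)$ such that $s$ vanishes to order $>m$ at $x$; then so does $t$. Let $r:=\dim W_k/W'$. Write $u=P/Q$ as in Lemma~\ref{L:present}. For $k$ sufficiently divisible, \eqref{e:Ln} provides a section $\sigma$ of $k(L_n-q^nH)$ with $\sigma(x)\ne0$. The forms $P'$ of degree $k(q^n-\delta)\ge m$ realize all $m$-jets at $x$. The pair $(\sigma Q^kP',\sigma P^kP')$ lies in $W_k$ for $P'$ in a subspace of codimension $o(k^2)$. Hence
\begin{equation}\label{e:r}
r\ge\tfrac12\delta^{22/15}k^2-o(k^2).
\end{equation}

\emph{Local estimates.} Choose local parameters $z$ and an affine chart of $\PP^M$ at each of the finitely many points of the cycle. The affine coordinates, and the maps attached to the edges, are finitely many power series obtained from the implicit function theorem. So there is an integrable function $c(v)\ge0$ such that on the polydisc $\|z\|_v\le e^{-c(v)}$ these series converge, the coordinates are bounded by $e^{c(v)}$, and the maps are bounded by $e^{c(v)}\|z\|_v$. Thus the affine coordinates of $\gamma_{\pm n}$ are bounded by $e^{c(v)}$ on the polydisc of radius $e^{-(n+1)c(v)}$.

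Trivialize $L_n$ near $x$ using these charts, and let $\varphi_\nu$ be the linear form on $V_k$ given by the coefficient of $z^\nu$. Cauchy's estimates give
\begin{equation}\label{e:cauchy}
h(\varphi_\nu)\le C(k+mn)+O(\log k)\quad\text{for $|\nu|\le m$}.
\end{equation}

\emph{Integration over the places.} Order monomials by degree and then lexicographically. Choose a basis $(s_i,t_i)$, $1\le i\le r$, of a complement of $W'$ such that the lowest monomials $z^{\nu_i}$ of the $s_i$ are increasing. Then $|\nu_i|\le m$, and the matrices $(\varphi_{\nu_j}(s_i))$ and $(\varphi_{\nu_j}(t_i))$ are triangular. Their determinants are $\Delta\ne0$ and $u(x)^{kr}\Delta$. Let $w'$ be a Pl\"ucker vector of $W'$, and let $w$ be its wedge product with this basis. The linear forms involved vanish on $W'$, so contracting them with $w$ gives, at every place,
\[
|\Delta|_v\max\{1,|u(x)|_v\}^{kr}\,\|w'\|_v\le\|w\|_v\prod_j\|\varphi_{\nu_j}\|_v.
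\]
By the product formula,
\[
kr\,h(u(x))+h(W')\le h(W_k)+\sum_jh(\varphi_{\nu_j}).
\]
We can drop $h(W')$ by~\eqref{e:nonneg}. Divide by $kr$, let $k\to\infty$, and use \eqref{e:hW}--\eqref{e:cauchy}. This gives $h(u(x))\le C(1+\ell(u)+n)\delta^{11/15}$. Since $n=O(\log2\delta)$ and $11/15<3/4$, we are done.
\end{proof}

\begin{corollary}\label{C:finite}
If a component of $\cG$ contains a cycle, then every infinite reduced path in this component visits only finitely many vertices.
\end{corollary}
\begin{proof}
After changing an initial segment, the path $(y_l)_{l\ge0}$ starts at a point $x$ on a cycle. Write $y_l=\gamma(x)$, where $\gamma$ is a word of length $l$. Apply Proposition~\ref{P:key} to the functions $(\xi_i/\xi_j)\circ\gamma$, with $j$ such that $\xi_j(y_l)\ne0$. The invariance of $\ell$ and~\eqref{e:q} give $h(y_l)=O(q^{33l/40})$.

By~\eqref{e:convh} there is a constant $B_0$ such that $h_l:=h(y_l)-B_0$ satisfies $h_{l+1}+h_{l-1}\ge(q+1)h_l$. If $h_l>\max\{h_{l-1},0\}$ for some $l$, then $h_{l+j}\ge q^jh_l$ for all $j\ge0$, which is impossible. So $h(y_l)$ is bounded. All $y_l$ are defined over $F(x)$, and the Northcott property applies.
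\end{proof}

\subsection{A second loop}
For a vertex $x$ of $\cG$, let $\Gamma_x$ be the group of words of closed paths at $x$. It is isomorphic to $\pi_1(\cG,x)$. Its elements fix $x$ and are local isomorphisms there.

\begin{lemma}\label{L:loop}
There is a Zariski closed set $Z'\subsetneq X$ such that $\Gamma_x$ is non-abelian for every $x\notin Z'$ lying on a cycle.
\end{lemma}
\begin{proof}
For $s\in S$ and $j\ge1$, let $D_j(s)$ be the set of $y\in U$ from which there is no reduced path of length $j$ with first letter $s$. This is a proper closed subset of $U$, increasing with $j$.

The number $m$ of vertices of $\cG'$ with fewer than four edges is finite. Suppose the reduced paths in $\cG'$ from some curve, with first letter $s$, have bounded length. Since $\cG'$ has no cycles, they fill a finite tree. All but at most $m$ of its non-root vertices have three children, so there are at most $2m$ non-root vertices. Hence, for $R:=2m+1$, every curve contained in $D_{R+1}(s)$ is contained in $D_R(s)$. In other words, the set $\Phi:=\bigcup_s(D_{R+1}(s)\smallsetminus D_R(s))$ is finite. Let $Z'$ be the union of the closures of the $D_R(s)$ and of the finite components of $\cG$ that meet $\Phi$.

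Suppose that $x$ lies on a cycle and that $\Gamma_x$ is abelian, hence cyclic. The component of $x$ is then a single loop through $x$ with trees attached. These trees are finite, by K\"onig's lemma and Corollary~\ref{C:finite}. Choose $s\in S$ not used by the loop at $x$. The reduced paths from $x$ with first letter $s$ have bounded length. Either $x\in D_R(s)$, or a longest such path has length at least $R$. In the latter case, its vertex $R$ steps before the end lies in $\Phi$. In both cases $x\in Z'$.
\end{proof}

By Lemma~\ref{L:saddle}, $f$ has a saddle point $x\in\Supp\mu$ whose orbit avoids $Z\cup Z'$. We fix $x$ and enlarge $F$ so that $x\in X(F)$. Then $\Gamma_x$ contains a positive power $\alpha$ of $f$ and an element $\beta$ not commuting with $\alpha$. The group $\Gamma_0:=\langle\alpha,\beta\rangle$ is free of rank two, and remains so if $\alpha$ and $\beta$ are replaced by positive powers. Let $\rho\colon\Gamma_0\to\mathrm{GL}_2(F)$ be the derivative at $x$.

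\section{$p$-adic dynamics}\label{S:padic}
\begin{theorem}\label{T:lin}
After replacing $\alpha$ and $\beta$ by positive powers, the Zariski closure of $\rho(\Gamma_0)$ contains $\mathrm{SL}_2$, and there is a formal isomorphism $\Psi\colon(\mathbb{A}^2,0)\to(X,x)$ over $F$ such that $\gamma\circ\Psi=\Psi\circ\rho(\gamma)$ for all $\gamma\in\Gamma_0$.
\end{theorem}

\subsection{Fixed points in a $p$-adic disc}
Choose local parameters $z$ at $x$ that are affine functions in a chart of $\PP^M$. Consider the expansions in $z$ of $\alpha^{\pm1}$ and $\beta^{\pm1}$. For each vertex of the two loops, consider also the pullbacks to $x$ of affine coordinates and of a local equation of $Z$ at that vertex. All these series have coefficients in a finitely generated ring with fraction field $F$. We may assume that the equations of $Z$ have invertible constant terms. By Cassels~\cite{Cas}, the ring embeds in $\Z_p$ for some prime $p\ge3$. Extend this to an embedding $\bF\subset\bar\Q_p$.

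Put $z=pw$, and let $\mathbb{D}\subset\bar\Q_p^2$ be the closed unit bidisc in the variable $w$. Then $\mathbb{D}$ is a $\Gamma_0$-invariant subset of $U(\bar\Q_p)$, and from each of its points every word in $\Gamma_0$ can be followed without leaving $U$. The maps $\alpha$ and $\beta$ have coordinates in $\Z_p\langle w\rangle$ and are linear modulo $p$. Passing to powers, we may assume that they are the identity modulo $p$. By the Bell--Poonen theorem~\cite{Poo}, every $\gamma\in\Gamma_0$ is then the time-one map of an analytic flow $(\gamma^t)_{t\in\Z_p}$. Let $\eta_\gamma$ be its vector field.

\begin{lemma}\label{L:fixed}
Let $\gamma\in\Gamma_0\smallsetminus\{1\}$. The fixed points of $\gamma$ in $\mathbb{D}$ are isolated. Further, there is a neighborhood $\mathbb{D}'\subset\mathbb{D}$ of $0$, independent of $\gamma$, in which $0$ is the only fixed point.
\end{lemma}
\begin{proof}
A curve of fixed points meeting $\mathbb{D}$ would give a closed reduced path in $\cG'$, and there is none. So a fixed point $y\in\mathbb{D}$ is isolated and defined over $\bF$. Its component in $\cG$ contains a cycle. By Corollary~\ref{C:finite}, $y$ is periodic for $\alpha$. The analytic map $t\mapsto\alpha^t(y)$ thus takes the value $y$ infinitely often on $\Z_p$, whence $\eta_\alpha(y)=0$.

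As $x$ is a saddle, the eigenvalues of $\rho(\alpha)$ are not roots of unity. So the linear part $\log\rho(\alpha)$ of $\eta_\alpha$ is invertible, and $0$ is an isolated zero of $\eta_\alpha$.
\end{proof}

\begin{lemma}\label{L:faithful}
The representation $\rho$ is faithful.
\end{lemma}
\begin{proof}
Suppose $\gamma\ne1$ and $\rho(\gamma)=1$. Consider $\gamma\alpha^t(w)-w$. For $t=0$, it has an isolated zero of multiplicity at least two at the origin. For small $t\ne0$, the origin is a simple zero. By conservation of the multiplicity, for large $n$ the element $\gamma\alpha^{p^n}\ne1$ has another fixed point in $\mathbb{D}'$. This contradicts Lemma~\ref{L:fixed}.
\end{proof}
In particular, $\rho(\Gamma_0)$ is not virtually solvable, so its Zariski closure contains $\mathrm{SL}_2$.

\subsection{Proof of Theorem~\ref{T:lin}}
Let $\fg$ be the closure, for the Gauss norm, of the $\Q_p$-span of the fields $\eta_\gamma$. It is invariant under $\Gamma_0$, hence under the flows $\gamma^t$. Differentiating in $t$ shows that $\fg$ is a Lie algebra.

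\emph{No element of $\fg$ has a nondegenerate zero at a nonzero point $y\in\mathbb{D}'\cap\Z_p^2$.} Indeed, such a zero persists under small perturbations, by Hensel's lemma. So we may assume that the element is $\eta=\sum_ic_i\eta_{\gamma_i}$ with $c_i\in\Z$. For $g_n:=\prod_i\gamma_i^{c_ip^n}$ we have $p^{-n}(g_n-\mathrm{id})\to\eta$. For large $n$, the element $g_n\ne1$ then has a fixed point close to $y$, contrary to Lemma~\ref{L:fixed}.

Let $\fg_0\subset\mathfrak{gl}_2(\Q_p)$ be the algebra of linear parts at $0$. If it were solvable, then $\rho(\alpha)$ and $\rho(\beta)$ would be simultaneously triangular over $\bar\Q_p$, contrary to Lemma~\ref{L:faithful}. Hence $\fg_0\supset\fsl_2$.

\emph{The map $\fg\to\fg_0$ is injective.} Otherwise there is $\zeta\in\fg$ whose lowest homogeneous term $\zeta_k$ has degree $k\ge2$. We claim that there are $y\in\Z_p^2\smallsetminus\{0\}$ and $B\in\fsl_2(\Q_p)$ such that $Bw+\zeta_k(w)$ has a nondegenerate zero at $y$. For any $y\ne0$ we can solve $By=-\zeta_k(y)$. The Jacobian $J=B+D\zeta_k(y)$ then satisfies $Jy=(k-1)\zeta_k(y)$. There are two cases.
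\begin{itemize}
\item Suppose $\zeta_k(y)$ and $y$ are independent for some $y$. We may add to $B$ any multiple of the nilpotent matrix with kernel and image $\Q_py$. This changes $\det J$ by an arbitrary multiple of $\det(Jy,y)\ne0$, so we can make $J$ invertible.
\item Otherwise $\zeta_k(w)=\phi(w)w$ for a polynomial $\phi$. Choose $y$ with $\phi(y)\ne0$. The eigenvalues of $J$ are $(k-1)\phi(y)$ and $2\phi(y)$.
\end{itemize}
This proves the claim. Now pick $\eta\in\fg$ with linear part $B$. In the coordinate $w'=w/\e$, the field $\eta+\e^{1-k}\zeta\in\fg$ tends to $Bw'+\zeta_k(w')$ as $\e\to0$ in $\Q_p$. So it has a nondegenerate zero close to $\e y$, a contradiction.

Thus $\fg$ is isomorphic to $\fsl_2$ or $\mathfrak{gl}_2$. A semisimple Lie algebra of formal vector fields vanishing at the origin is formally linearizable~\cite{Her}. A formal vector field commuting with the linear $\fsl_2$ is a multiple of the Euler field. So all of $\fg$, and with it $\Gamma_0$, is linearized by a formal map $\Psi$ over $\Q_p$ that is tangent to the identity.

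Given the terms of lower degree, the term of degree $k\ge2$ of $\Psi$ solves a linear system. The solution is unique, since there is no nonzero $\mathrm{SL}_2$-equivariant homogeneous map $\mathbb{A}^2\to\mathbb{A}^2$ of degree $k$. By induction, $\Psi$ is defined over $F$.\qed

\section{Complex dynamics}\label{S:complex}
We now view $\Psi$ as a formal map over $\C$. From here on, $\lambda$ denotes the dynamical degree of $\alpha$. Choose linear coordinates $(z_1,z_2)$ in which $A:=\rho(\alpha)$ is diagonal, with eigenvalues $|\kappa_1|>1>|\kappa_2|$. Fix $\gamma_0\in\Gamma_0$ such that all entries of $\rho(\gamma_0)$ are nonzero.

\subsection{Convergence and growth}
For $E\subset\PP^1$, let $\hat E\subset\C^2$ be the cone over $E$. We use the Bernstein--Walsh inequality in the following form; compare~\cite{SW}.
\begin{itemize}
\item[(BW)] If $E$ is compact and nonpolar, there is $C_E>0$ with the following property. If $\chi\ge0$ satisfies $\chi(tz)=|t|\chi(z)$, $\log\chi$ is psh or $\equiv-\infty$, and $\chi\le\|\cdot\|$ on $\hat E$, then $\chi\le C_E\|\cdot\|$ on $\C^2$.
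\end{itemize}
This applies in particular to the Minkowski functional of a balanced pseudoconvex domain.

\begin{proposition}\label{P:entire}
The series $\Psi$ converges and extends to a meromorphic map $\C^2\dashrightarrow X$. Write $\Psi=[\psi_0:\dots:\psi_M]$, where the $\psi_i$ are entire with isolated common zeros, and set
\[
\mathcal{N}(z):=\frac1{2\pi}\int_0^{2\pi}\log\|\psi(e^{i\theta}z)\|\,d\theta-\log\|\psi(0)\|.
\]
Then $\mathcal{N}(z)=O(1+\|z\|^{\sigma_j+\e})$ for $j=1,2$ and all $\e>0$, where $\sigma_j:=\log\lambda/\big|\log|\kappa_j|\big|$.
\end{proposition}
\begin{proof}
Set $a_1:=\alpha^n$ and $a_2:=\gamma_0\alpha^n$. Choose a disc $\{|z_2|\le R|z_1|\}\subset\PP^1$ containing $\rho(\gamma_0)[1:0]$ in its interior. For large $n$, the maps $\rho(a_i)$ send this disc onto disjoint discs in its interior. They expand vectors in the corresponding cone by a factor at least $c|\kappa_1|^n\ge2$, with $c$ independent of $n$. The limit set $E$ of this pair of contractions has positive Hausdorff dimension, so it is nonpolar. Every $z\in\hat E$ can be written
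\begin{equation}\label{e:back}
z=\rho(a_i)z'\quad\text{with $z'\in\hat E$ and $\|z\|\ge c|\kappa_1|^n\|z'\|$}.
\end{equation}

Let $m_k$ be the maximum of the norm of the degree $k$ term of $\Psi$ on unit vectors in $\hat E$. From $\Psi(z)=a_i(\Psi(z'))$ we get
\[
m_k\le2^{-k}\sum_{j\ge1}C^j\sum_{k_1+\dots+k_j=k}m_{k_1}\cdots m_{k_j}.
\]
For large $k$, the term $j=1$ can be absorbed in the left-hand side. So, for some $C'$, the series $\sum m_kt^k$ is majorized by the convergent solution of $y=m_1t+C'\sum_{j\ge2}(Cy)^j$. By (BW), $\Psi$ converges on a ball $\mathbb{B}$.

The formula $\gamma\circ\Psi\circ\rho(\gamma)^{-1}$ extends $\Psi$ meromorphically to the balanced domain $\bigcup_\gamma\rho(\gamma)\mathbb{B}$. This domain contains $\hat E$, by~\eqref{e:back}. Its envelope of holomorphy is balanced and pseudoconvex, and so equals $\C^2$ by (BW). Meromorphic functions extend to the envelope of holomorphy~\cite{JP}, so $\Psi$ extends to $\C^2$.

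By Lemma~\ref{L:present}, $a_i$ is given by forms $P$ of degree $d\le C\lambda^n$ that do not all vanish at $x$. Then $P\circ\psi=\phi\cdot(\psi\circ\rho(a_i))$, where $\phi$ is entire and $\phi(0)\ne0$. Jensen's inequality gives $\mathcal{N}\circ\rho(a_i)\le d\,\mathcal{N}+O(1)$. Take $n$ so large that $C\lambda^n\le(c|\kappa_1|^n)^{\sigma_1+\e}$. Iterating~\eqref{e:back} gives the desired bound on $\hat E$ for $j=1$. The sets $\{\mathcal{N}<t\}$ are balanced and pseudoconvex, so (BW) extends the bound to $\C^2$. For $j=2$, use $\alpha^{-1}$.
\end{proof}

\subsection{The currents in linearizing coordinates}
Let $S_1$ and $S_2$ be the pullbacks of $T^+$ and $T^-$ under $\Psi$, with any part carried by curves removed. They do not charge analytic curves, and $A^*S_1=\lambda S_1$ and $(A^{-1})^*S_2=\lambda S_2$. Their supports contain $0$, since $x\in\Supp\mu$.

\begin{lemma}\label{L:vertical}
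There are Radon measures $\nu_1$ and $\nu_2$ on $\C$, without atoms, such that $S_j=z_j^*\nu_j$.
\end{lemma}
\begin{proof}
We treat $j=1$ and write $\sigma=\sigma_1$. Let $\Theta(a,b)$ be the average of a psh potential of $S_1$ over the torus $|z_1|=e^a$, $|z_2|=e^b$. This function is finite, convex, and nondecreasing in each variable. After adding a constant, it satisfies
\[
\Theta(a+\log|\kappa_1|,b+\log|\kappa_2|)=\lambda\,\Theta(a,b).
\]
Let $\omega$ be the Fubini--Study form. We have $T^+\le C\omega+dd^cG^+$ with $G^+\le0$ quasi-psh, and the difference between the two sides is smooth. After pulling back, the difference between the right-hand side and $S_1$ is positive, closed, and smooth near $0$. The torus averages of its potential are therefore bounded below. So Proposition~\ref{P:entire} gives
\[
\Theta(a,b)\le C_\e\exp\big((\sigma+\e)\max\{a,b,0\}\big).
\]

Fix a small $\delta>0$. For $t>0$, let $n$ be minimal such that $a':=-\delta t+n\log|\kappa_1|$ is at least $t+n\log|\kappa_2|$. For large $t$ we have $0\le a'\le Ct$. Since $\lambda=|\kappa_1|^\sigma$,
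\[
\Theta(-\delta t,t)\le C_\e\lambda^{-n}e^{(\sigma+\e)a'}=C_\e e^{-\sigma\delta t+\e a'}.
\]
For small $\e$ this is bounded in $t$. By convexity, $\Theta$ is nonincreasing in the direction $(-\delta,1)$. Letting $\delta\to0$, we find that $\Theta$ does not depend on $b$.

Thus the potential is harmonic on almost every vertical line, that is, $S_1\wedge i\,dz_1\wedge d\bar z_1=0$. Being positive and closed, $S_1$ is the pullback of a measure under $z_1$. This measure has no atoms, because $S_1$ does not charge curves.
\end{proof}

\subsection{Periods}
A \emph{deck germ} is a germ of biholomorphism $\phi$ of $\C^2$ with $\Psi\circ\phi=\Psi$. It preserves $S_1$ and $S_2$. It also preserves $S_3:=\rho(\gamma_0)^*S_1$, which is the pullback of $\gamma_0^*T^+$ outside curves. Let $\Pi$ be the group of maps $z\mapsto cz+w$, with $c\in\C^*$ and $w\in\C^2$, that leave $\Psi$ invariant.

\begin{lemma}\label{L:deck}
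Every deck germ at a point of $\Supp S_1\cap\Supp S_2$ belongs to $\Pi$.
\end{lemma}
\begin{proof}
Each $S_j$ has the form $l^*\nu$, for a linear form $l$ and a measure $\nu$ without atoms. If a deck germ $\phi$ is defined at a point of $\Supp S_j$, then $dl\wedge d(l\circ\phi)$ vanishes on $\Supp S_j$. This support is not locally contained in a curve, so
\begin{equation}\label{e:fol}
dl\wedge d(l\circ\phi)\equiv0.
\end{equation}
Taking $j=1,2$, we get $\phi(z)=(\phi_1(z_1),\phi_2(z_2))$.

We claim that $\phi_2$ can be continued analytically, as a local biholomorphism, to a dense subset of $\C$. For a general $c$ in the domain of $\phi_1$, the entire curves $\Psi(c,\cdot)$ and $\Psi(\phi_1(c),\cdot)$ are nonconstant and share a germ of image. Both lift to the Riemann surface obtained by maximal analytic continuation of this germ of curve. Its universal cover must be $\C$ or $\PP^1$. So there are nonconstant meromorphic functions $Q$ and $Q'$ on $\C$ with $Q'\circ\phi_2=Q$. By Iversen's theorem~\cite{Nev}, a branch of the inverse of $Q'$ at a point of a domain continues, within that domain, to a dense subset. The claim follows by applying this along a chain of discs on which $Q$ is injective.

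The support of $S_3$ contains a line $c_1z_1+c_2z_2=0$ with $c_1c_2\ne0$. By the claim, $\phi$ continues to a deck germ at a point of this line. There, \eqref{e:fol} with $l=c_1z_1+c_2z_2$ reads $\phi_1'(z_1)=\phi_2'(z_2)$. So both derivatives equal the same constant.
\end{proof}

Let $\mathbb{B}$ be a small bidisc around $0$ on which $\Psi$ is an embedding. On $\mathbb{B}$ we have $\Psi^*\mu=\nu_1\times\nu_2\ne0$. By Poincar\'e recurrence, for almost every $z\in\mathbb{B}$ there are infinitely many $n>0$ such that $\alpha^n(\Psi(z))=\Psi(z^{(n)})$ with $z^{(n)}\in\mathbb{B}\cap\Supp(\nu_1\times\nu_2)$. Since $\mu$ does not charge curves, we may assume that every $\alpha^n$ is a local isomorphism at $\Psi(z)$. Then $\Psi$ is a local isomorphism at $A^nz$, and there is a deck germ taking $z^{(n)}$ to $A^nz$. By Lemma~\ref{L:deck},
\begin{equation}\label{e:rec}
A^nz\in\Pi\cdot\mathbb{B}\quad\text{for infinitely many $n>0$}.
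\end{equation}
Almost surely $z_1\ne0$, so that $A^nz\to\infty$. Hence $\Pi$ is nontrivial.

The group $\Pi$ is normalized by $\rho(\Gamma_0)$. As $\Psi$ is injective near $0$, no nontrivial element of $\Pi$ fixes $0$. The commutator of such an element with $A$ is therefore a nontrivial translation. So the translations in $\Pi$ form a nonzero discrete subgroup $\Lambda\subset\C^2$, invariant under $\rho(\Gamma_0)$.

There is no $\rho(\Gamma_0)$-invariant complex line. Hence the real span of $\Lambda$ is either $\C^2$ or a totally real plane, and $T:=\C^2/\Lambda$ is either a compact torus or $\Gm^2$. The group $G:=\Pi/\Lambda$ is identified with a group of scalars preserving $\Lambda$, so it is finite and cyclic. The map $\Psi$ descends to a meromorphic map $\pi\colon T\dashrightarrow X$.

\begin{proposition}\label{P:quotient}
The surface $T$ and the map $\pi$ are algebraic, and $\pi$ induces a birational map $T/G\dashrightarrow X$. Moreover, $|\kappa_1\kappa_2|=1$. We have $\lambda=|\kappa_1|^2$ if $T$ is compact and $\lambda=|\kappa_1|$ otherwise.
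\end{proposition}
\begin{proof}
We have $|\kappa_1\kappa_2|=1$ because $A$ preserves $\Lambda$. If $T$ is compact, then it has algebraic dimension two. So it is an abelian surface and $\pi$ is rational. Then $\lambda=|\kappa_1|^2$, since dynamical degrees are invariant under generically finite semiconjugacies.

Suppose $T=\Gm^2$. We may assume $\Lambda\subset\R^2$. Then $z_1(\Lambda)$ is dense in $\R$, so $\nu_1$ is invariant under real translations. Imaginary parts are bounded on $\Pi\cdot\mathbb{B}$, so~\eqref{e:rec} shows that $z_1$ is real for almost every $z\in\mathbb{B}$. Using $A^*S_1=\lambda S_1$, we see that $\nu_1$ is a multiple of Lebesgue measure on $\R$ and that $\lambda=|\kappa_1|$.

To prove that $\pi$ is rational, use coordinates $w$ in which $\Lambda=\Z^2$, and set $y:=\operatorname{Im}w$. Average $\pi^*\omega$ over the compact torus $\R^2/\Lambda$. The result is a positive closed current $i\sum c_{jk}(y)\,dw_j\wedge d\bar w_k$. Closedness implies that $(\operatorname{Re}c_{jk})$ is the Hessian of a convex function $\varphi$ on $\R^2$.

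The currents $(\alpha^n)^*\omega$ have mass $O(\lambda^{|n|})$. Pullback of positive closed $(1,1)$-currents by $\pi$ is continuous, so $(A^n)^*\pi^*\omega$ has mass $O(\lambda^{|n|})$ on each compact subset of $T$. Hence the Laplacian of $\varphi\circ A^n$ has mass $O(\lambda^{|n|})$ on the disc $\|y\|\le2$. For the convex function $\tilde\varphi(y):=\varphi(y)+\varphi(-y)-2\varphi(0)\ge0$, this gives
\[
\tilde\varphi(A^ny)=O(\lambda^{|n|})\quad\text{for $\|y\|\le1$ and $n\in\Z$}.
\]
Since $|\kappa_1|=|\kappa_2|^{-1}=\lambda$, the function $\tilde\varphi$ grows at most linearly on both eigenlines, and thus everywhere by convexity. It follows that $\varphi$ is Lipschitz. So the integral of $c_{jj}$ in the variable $y_j$ is uniformly bounded. This means that $\pi$ has finite area, and hence is rational, on almost every fiber of each of the two projections $\Gm^2\to\Gm$. A meromorphic function that is separately rational in this sense is rational.

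Finally, take a typical point $z\in\mathbb{B}$ for $\nu_1\times\nu_2$. Its image $\Psi(z)$ has $\deg\pi$ preimages in $T$, and $\pi$ is a local isomorphism at each of them. By Lemma~\ref{L:deck}, they form a single $G$-orbit. So $\deg\pi=\#G$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
Let $\iota\colon X\dashrightarrow T/G$ be the birational map just obtained. It remains to lift an arbitrary $g\in\Gamma$ to $T$. Enlarge $F$ so that $T$, $G$, $\iota$ and $g$ are defined over it and (IH) applies to $\langle f,f',g\rangle$. Proposition~\ref{P:key} holds over this field too.

Let $\hat h$ be the N\'eron--Tate height of a symmetric ample line bundle on $T$, or the sum of the heights of the coordinates if $T=\Gm^2$. The information on the eigenvalues in Proposition~\ref{P:quotient} gives $c>0$ such that
\begin{equation}\label{e:NT}
\hat h(A^nt)+\hat h(A^{-n}t)\ge c\lambda^n\hat h(t)\quad\text{for $t\in T(\bF)$ and $n\ge0$}.
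\end{equation}
In the abelian case one compares Hermitian forms, and for $\Gm^2$ one argues place by place. Choose an embedding of $T/G$ in a projective space, with coordinates $\zeta_i$, such that $\hat h\le C(1+h\circ\zeta)$.

By Lemma~\ref{L:saddle}, the periodic points of $f$ that lie on a cycle of $\cG$ are Zariski dense. Let $y$ be such a point, chosen so that $g$ is a local isomorphism at $y$ and $\iota$ is a local isomorphism at $y$ and $g(y)$. Let $t$ and $t'$ in $T$ lie over $\iota(y)$ and $\iota(g(y))$.

For $n\in\Z$, choose $j$ with $\zeta_j(A^nt')\ne0$. The rational functions $(\zeta_i/\zeta_j)\circ\iota\circ\alpha^n\circ g$ are regular at $y$, where their values are the coordinates of $\zeta(A^nt')$. They have degree $O(\lambda^{|n|})$, and $\ell$ is bounded on them by invariance. So Proposition~\ref{P:key} gives $\hat h(A^nt')=O(\lambda^{3|n|/4})$. By~\eqref{e:NT}, $\hat h(t')=0$, so $t'$ is a torsion point. The same argument with $g$ replaced by the identity shows that $t$ is a torsion point.

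Thus some component of the correspondence induced by $g$ in $T\times T$ is generically finite over both factors and has Zariski dense torsion points. By the theorems of Raynaud~\cite{Ray} and Laurent~\cite{Lau}, it is a translate of an algebraic subgroup. So there is an affine automorphism $\phi$ of $\C^2$ with $g\circ\Psi=\Psi\circ\phi$. Since $g$ is birational, $\phi$ normalizes $\Pi$, and hence $\Lambda$. It descends to an automorphism of $T$ that induces $g$.\qed

\subsection{Proofs of Theorems~\ref{ThmA} and~\ref{ThmB}}
Theorem~\ref{ThmB} follows from Lemma~\ref{L:IH} and Theorem~\ref{T:main}. So does Theorem~\ref{ThmA} when $\langle f,g\rangle$ is non-elementary. If this group is elementary, then by~\S\ref{S:groups} it is either virtually cyclic, in which case $f$ and $g$ share an iterate, or exceptional with $G$ trivial.\qed

\subsection{Proof of Corollary~\ref{CorC}}
Suppose that $f$ and $g$ do not share an iterate. Apply Theorem~\ref{ThmA} on a smooth projective model of $X_0$. We get a birational map $\iota\colon X_0\dashrightarrow T/G$ conjugating $f$ to an automorphism. The largest open subsets between which $\iota$ is an isomorphism are invariant.

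A loxodromic automorphism of a normal affine surface has no invariant curve~\cite{Abb23,Abb24}. The same holds on an abelian surface, where such a curve would have negative self-intersection. Hence $\iota$ is an isomorphism outside finite sets. By normality, $X_0$ and $T/G$ have the same regular functions. So $T=\Gm^2$ and $X_0\simeq T/G$. The only scalars in $\mathrm{GL}_2(\Z)$ are $\pm1$. Thus $G$ is trivial or, after a translation, generated by $t\mapsto t^{-1}$.\qed

\end{document}
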